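\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\CC{\mathcal{C}}
\def\TT{\mathcal{T}}
\def\II{\mathcal{I}}
\def\NN{\mathcal{N}}
\def\EE{\mathcal{E}}
\def\FF{\mathcal{F}}
\def\d{\mathrm{d}}
\def\one{\mathbf{1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\st}{star}

\title{Scaling limit of causal triangulations under conformal embedding}
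\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
A causal triangulation is a stack of rings of triangles. It is the standard discrete model of two-dimensional Lorentzian quantum gravity. We prove that a uniform causal triangulation with level lengths $\ell_t$ has conformal modulus asymptotic to $\pi^{-1}\sum_t (\log \ell_t)/\ell_t$. For the uniform infinite causal triangulation, it follows that level $n$ lies at conformal height $(1+o(1))(\log n)^2/2\pi$, and that the uniformized area measure converges after rescaling to the exponential of a one-dimensional Brownian motion with drift. We also prove that the effective resistance from the root to level $n$, which is the aspect ratio of the Smith embedding of the ball, is of order $(\log n)^2$. It was previously known to lie between $\log n$ and $n^{o(1)}$. The proof rests on an exact identity for the average modulus of two annuli glued with a uniform twist.
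\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}
A central problem about random planar maps is to describe them once they are drawn conformally. For the usual families, the expected limit is $\gamma$-Liouville quantum gravity (LQG). This has been proved for mated-CRT maps with $\gamma\in(0,2)$, under the Tutte embedding by Gwynne, Miller and Sheffield \cite{GMS21} and under the Smith embedding by Bertacco, Gwynne and Sheffield \cite{BGS25}. It has also been proved for uniform triangulations under the Cardy embedding \cite{HS23}, and recently for tree-weighted maps under the Tutte embedding, circle packing and Riemann uniformization \cite{Hol26,HY26}. These proofs rely on the mating of trees, in which the surface is built from two contour functions with correlation $-\cos(\pi\gamma^2/4)$.

\medskip\noindent
At the endpoint $\gamma=0$ the correlation is $-1$, and the continuum theory provides no surface to compare with. The discrete model, however, is well known. A plane tree and a dual tree whose heights move in lockstep form a \emph{causal triangulation}. Ambj{\o}rn and Loll \cite{AL98} introduced these maps as a model of Lorentzian quantum gravity; see also \cite{AGSW13}. The lengths of the levels form a critical branching process, whose scaling limit is understood \cite{SYZ13}. Much less is known about the geometry that results from gluing the levels together.
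\begin{itemize}
\item Durhuus, Jonsson and Wheater \cite{DJW10} proved recurrence. They used the Nash-Williams inequality, which gives a lower bound of order $\log n$ for the resistance from the root to level $n$.
\item Curien, Hutchcroft and Nachmias \cite{CHN20} proved that horizontal distances at level $n$ are $o(n)$ but at least $n^{1-o(1)}$. They deduced that the resistance is at most $n^{o(1)}$ and that the spectral dimension is $2$.
\end{itemize}
To our knowledge, neither the order of the resistance nor a scaling limit under any conformal embedding was known. This paper obtains both.

\subsection{Main result}

\subsubsection{Causal triangulations}
A \emph{layer} of type $(a,b)$ is a triangulated annulus with $a$ edges on its bottom circle and $b$ edges on its top circle, in which all vertices lie on the boundary and each triangle has exactly one side on the boundary. A triangle points \emph{up} if this side is on the bottom circle, and \emph{down} otherwise.

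\medskip\noindent
A \emph{profile} is a sequence $\ell=(\ell_0,\dots,\ell_T)$ of positive integers. For each $t$, take a cycle with vertices labelled by $\Z/\ell_t\Z$, called \emph{level} $t$. Join consecutive levels by independent uniformly chosen labelled layers, and call the result $\CC(\ell)$. If all labels but one on level $0$ are forgotten, this is a uniform rooted causal triangulation with profile $\ell$. We attach two numbers to it.
\begin{itemize}
\item Gluing equilateral triangles makes $\CC(\ell)$ a Riemann surface, conformally equivalent to $\R/\Z\times[0,M]$ for a unique $M$. We write $\Mod(\CC(\ell)):=M$.
\item Give each edge unit conductance. We write $\Res(\CC(\ell))$ for the effective resistance between levels $0$ and $T$. If these two levels are contracted to marked vertices, it is the ratio of height to circumference of the cylinder tiled by the Smith embedding \cite{BSST40,BGS25}.
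\end{itemize}

\subsubsection{Assumptions and statement of the main result}
Set
\begin{equation*}
m(\ell):=\frac1\pi\sum_{t=0}^{T-1}\frac{\log\ell_t}{\ell_t}.
\end{equation*}
We consider a sequence of profiles $\{\ell^n\}_{n\in\N}$ which satisfies the following as $n\to\infty$.
\begin{enumerate}[label={(H\arabic*)}]
\item\label{H1} (\textbf{Long levels}) $\min_t\ell^n_t\to\infty$.
\item\label{H2} (\textbf{Slow variation}) $\max_t|\ell^n_{t+1}/\ell^n_t-1|\to0$.
\item\label{H3} (\textbf{Enough levels}) $m(\ell^n)/\log\log(\max_t\ell^n_t)\to\infty$.
\end{enumerate}

\begin{theorem}[Main theorem]\label{th_main}
Under \ref{H1}, \ref{H2} and \ref{H3},
\begin{equation}\label{eq_main}
\frac{\Mod(\CC(\ell^n))}{m(\ell^n)}\longrightarrow1\qquad\text{in }L^1.
\end{equation}
Moreover, there is a universal $c>0$ such that $c\,m(\ell^n)\le\Res(\CC(\ell^n))\le m(\ell^n)$ with probability tending to one.
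\end{theorem}

\noindent
A stack of flat rings would have modulus proportional to $\sum_t1/\ell_t$. The extra logarithm has a simple source. The correspondence between the two sides of a layer differs from a rotation by a random walk bridge, and each of the $\log\ell_t$ scales of this bridge contributes equally to its $H^{1/2}$ energy. It is much less clear that these contributions can be added up, for two reasons.
\begin{itemize}
\item The problem is not perturbative. The correction exceeds the flat value by an unbounded factor, so the distortion at each scale acts on a geometry already strongly changed by the smaller scales. We use an exact identity, Proposition~\ref{pr_twist}, in place of a renormalization argument.
\item That identity only gives an expectation, and it concerns the surface with flat half-cylinders attached to its ends. We must show that the expectation comes neither from rare events nor from the attached ends.
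\end{itemize}

\subsection{Application to the uniform infinite causal triangulation}
Let $L_0=1$. Given $L_t$, let $L_{t+1}-1$ be a sum of $L_t+1$ independent variables with law $\P(G=k)=2^{-k-1}$, $k\ge0$. These are the generation sizes of a critical geometric Galton--Watson tree conditioned to survive. Given $(L_t)$, form $\CC(L_1,L_2,\dots)$ and join level $1$ to a root vertex by $L_1$ triangles. Up to conventions at the root, which play no role here, this is the \emph{uniform infinite causal triangulation} (UICT) \cite{DJW10}. By \cite{SYZ13}, $X^n_t:=L_{\lfloor nt\rfloor}/n$ converges in law, locally uniformly, to the diffusion
\begin{equation*}
\d X_t=2\,\d t+\sqrt{2X_t}\,\d B_t,\qquad X_0=0.
\end{equation*}

\noindent
The equilateral surface of the UICT, punctured at the root, is a.s.\ conformally equivalent to $\C/\Z$ (see Section~\ref{sec_uict}). Let $z$ be a conformal map onto $\C/\Z$ which sends the root to $-i\infty$. Choose any vertex $v_t$ on each level $t$, and normalize $z(v_1)=0$. We shrink the picture by the factor $\pi/\log n$, so that the cylinder becomes a line, and set
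\begin{equation*}
h_n(v):=\frac{\pi}{\log n}\bigl(\Im z(v)-\Im z(v_n)\bigr),\qquad\mu_n:=\frac1{n^2}\sum_v\delta_{h_n(v)}.
\end{equation*}
The sum is over all vertices other than the root.

\begin{theorem}[Conformal geometry of the UICT]\label{th_uict}
The following hold as $n\to\infty$.
\begin{enumerate}[(a)]
\item\label{u_a} In probability, $\Im z(v)/(\log n)^2\to1/(2\pi)$, uniformly over the vertices $v$ of level $n$.
\item\label{u_b} Let $\Theta_t:=\int_1^t\d s/X_s$, and let $\mu$ be the image of $X_t\,\d t$ under $\Theta$. Then
\begin{equation*}
\bigl(X^n,\ (h_n(v_{\lfloor nt\rfloor}))_{t>0},\ \mu_n\bigr)\longrightarrow(X,\Theta,\mu)
\end{equation*}
in law, locally uniformly in the first two coordinates and vaguely in the third.
\item\label{u_c} With probability tending to one, the effective resistance between the root and level $n$ lies between $c(\log n)^2$ and $(\log n)^2$, for a universal $c>0$.
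\end{enumerate}
\end{theorem}

\noindent
By It\^o's formula, $\log X$ is a Brownian motion with drift in the clock $\Theta$. Hence
\begin{equation*}
\mu(\d u)=X_1^2\,e^{2\sqrt2\,W_u+2u}\,\d u\qquad\text{on }[0,\infty),
\end{equation*}
where $W$ is a standard Brownian motion independent of $X_1$. Thus the limit is a one-dimensional Liouville measure.

\begin{remark}
We obtain the sharp constant and the scaling limit for the Riemann uniformization. For the Smith embedding we obtain the order of the aspect ratio, but not the constant. We also prove nothing about the embedding at the scale of the circumference of the cylinder, where we expect the area measure to become uniform.
\end{remark}

\subsection{Outline}
Section~\ref{sec_setup} introduces the \emph{capped modulus} of an annulus with parametrized boundary. In Section~\ref{sec_prop} we show that it is additive on average when two annuli are glued with a uniform twist. The reason is that the complex modulus depends holomorphically on the twist. This fact underlies Arnold's complex rotation number; see \cite{BG15}. Averaging a holomorphic quantity over a rotation is Herman's method \cite{Her83}, and our identity is an analogue for annuli of the Herman--Avila--Bochi formula for products of matrices \cite{AB02}.

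\medskip\noindent
Section~\ref{sec_proof} contains the proof of Theorem~\ref{th_main}. The twists between layers are integers, so we first make every $K$-th twist continuous, at a relative cost $O(1/K)$. We then compute the capped modulus of a block of $K$ layers and prove a moment bound of order slightly above one. A law of large numbers completes the argument. Theorem~\ref{th_uict} is deduced in Section~\ref{sec_uict}. Appendix~\ref{sec_app} collects elementary moment estimates.

\section{Background and setup}\label{sec_setup}

\subsection{Basic definitions}
Let $\TT:=\C/\Z$ and $\TT^\pm:=\{w\in\TT:\pm\Im w\ge0\}$. We write $\|\cdot\|_q$ for the $L^q$ norm of a random variable, and $a\lesssim b$ if $a\le Cb$ for a constant $C$ whose dependence is stated in context.

\medskip\noindent
For a real function $u$ on a Riemann surface, let $D_N(u):=\int_N|\nabla u|^2$. We omit $N$ if it is the whole surface. For holomorphic $f$, let $\Area_f(N):=D_N(\Re f)$, which is the area of $f(N)$ when $f$ is injective. Two conformal structures differ by \emph{distortion at most $\Lambda$} if their Dirichlet energy densities agree up to a factor $\Lambda$.

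\medskip\noindent
For $V:\R/\Z\to\R$ and $y\ge0$, set
\begin{equation*}
\NN_V(y):=\sum_{k\in\Z}2\pi|k|\,|\widehat V_k|^2e^{-4\pi|k|y}.
\end{equation*}
This is the energy above height $y$ of the bounded harmonic extension of $V$ to $\TT^+$. By Parseval's identity,
\begin{equation}\label{eq_douglas}
\NN_V(0)=\frac\pi2\iint\frac{(V(x)-V(x'))^2}{\sin^2\pi(x-x')}\,\d x\,\d x'.
\end{equation}

\subsection{Annuli}
By an \emph{annulus} we mean a compact piecewise flat annulus $A$, with a measurable conformal structure of bounded distortion, and with bi-Lipschitz parametrizations by $\R/\Z$ of its bottom and top circles. A multivalued function has \emph{period one} if it increases by $1$ around $A$. We use the classical formulas
\begin{equation}\label{eq_var}
\begin{aligned}
\Mod(A)&=\min\{D(u):u\text{ has period one}\},\\
\Mod(A)^{-1}&=\min\{D(u):u=0\text{ on the bottom},\ u=1\text{ on the top}\}.
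\end{aligned}
\end{equation}
The first shows that $\Mod$ is superadditive over disjoint essential subannuli. We also need Teichm\"uller's estimate; see \cite[Chapter~2]{McM94}.

\begin{lemma}\label{lm_teich}
There is a universal $C_0$ with the following property. Let $A\subset\TT$ separate the two ends of $\TT$. Let $G$ be the minimal height of its top boundary minus the maximal height of its bottom boundary. Then $G\le\Mod(A)\le\max(G,0)+C_0$.
\end{lemma}

\subsection{The capped modulus}
Let $\widehat A$ be obtained by attaching the \emph{caps} $\TT^-$ and $\TT^+$ to the bottom and top of $A$, using the parametrizations. We denote by $w$ the coordinate on either cap. By the measurable Riemann mapping theorem, there is a unique conformal map $z_A:\widehat A\to\TT$ with $z_A-w\to0$ at the lower end. At the upper end, $z_A-w$ tends to some $\tau(A)\in\C/\Z$. Both convergences are exponentially fast. The \emph{capped modulus} of $A$ is
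\begin{equation*}
Y(A):=\Im\tau(A).
\end{equation*}
For $u$ of period one on $\widehat A$, and for single-valued $h$ on $\widehat A$, define
\begin{equation*}
\II(u):=D_A(u)+D_{\TT^-}(u-\Re w)+D_{\TT^+}(u-\Re w),\qquad
\Pi(h):=\int_{\rm top}h\,\d x-\int_{\rm bottom}h\,\d x.
\end{equation*}

\begin{lemma}\label{lm_capped}
\begin{enumerate}[(a)]
\item\label{c_a} $Y(A)=\II(\Re z_A)=\min_u\II(u)$. In particular, $Y(A)\ge\Area_{z_A}(A)\ge\Mod(A)$.
\item\label{c_b} If $h$ has finite energy and has limits at both ends, then $Y(A)\ge2\Pi(h)-D(h)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Cut both caps at distance $r$ from $A$. The image of the remaining surface has area $2r+Y(A)+o(1)$. On a cap, $z_A'-1$ has mean zero on horizontal circles, so that $\int|z_A'|^2=r+\int|z_A'-1|^2$. This gives $Y(A)=\II(\Re z_A)$.

If $v$ is single-valued with finite energy, then $\partial_xv$ has mean zero on these circles. The cross term in $\II(\Re z_A+v)$ is therefore a multiple of $\lim_r\int\nabla\Re z_A\cdot\nabla v$, which vanishes by harmonicity. This proves \ref{c_a}.

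For \ref{c_b}, let $u=\Re z_A$. The integral of $\d u\wedge\d h$ over $\widehat A$ is $h(+i\infty)-h(-i\infty)$. Subtracting the integrals of $\d\Re w\wedge\d h$ over the caps gives
\begin{equation*}
\Pi(h)=\int_A\d u\wedge\d h+\int_{\TT^-\cup\TT^+}\d(u-\Re w)\wedge\d h\le\sqrt{Y(A)D(h)}.\qedhere
\end{equation*}
\end{proof}

\section{Some properties of the capped modulus}\label{sec_prop}
The results of this section are deterministic. An annulus $P$ has a \emph{top collar} $C$ of height $\eta\le1$ if a neighborhood $C$ of its top circle is conformally $\R/\Z\times[-\eta,0]$, in a way that agrees with the boundary parametrization. Bottom collars are defined in the same way, and each statement below has an upside-down version.

\subsection{Averaging over the twist}
For $s\in\R$, let $P\circ_sB$ be the annulus obtained by gluing the point $x$ of the bottom of $B$ to the point $x+s$ of the top of $P$.

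\begin{proposition}\label{pr_twist}
Suppose that $P$ has a top collar, and write $z_s:=z_{P\circ_sB}$. Then
\begin{equation*}
\int_0^1Y(P\circ_sB)\,\d s=Y(P)+Y(B),\qquad\int_0^1\d z_s\,\d s=\d z_P\quad\text{on }P.
\end{equation*}
In particular, $\int_0^1\Area_{z_s}(N)\,\d s\ge\Area_{z_P}(N)$ for every Borel set $N\subset P$.
\end{proposition}
\begin{proof}
Let $\eta$ be the height of the collar, and let $s\in\C$ with $\Im s>-\eta$. In $P\circ_0B$, change the conformal structure of the collar by the affine map which fixes its bottom circle and translates its top circle by $s$. For real $s$ this produces $P\circ_sB$. For $\Im s>0$ it also inserts a flat cylinder of height $\Im s$ between $P$ and $B$.

The Beltrami coefficient is holomorphic in $s$ and vanishes on the caps. By the Ahlfors--Bers theorem \cite{AB60}, a continuous lift $\tau(s)$ of the complex modulus is holomorphic in $s$, and so is $z_s(w)$ for each $w\in\TT^-$. The functions $\tau(s)-s$ and $z_s(w)-w$ are $1$-periodic.

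Let $\Im s\to\infty$. The inserted cylinder exhausts the upper cap of $\widehat P$. By compactness of normalized univalent functions, $z_s\to z_P$ locally uniformly on $\widehat P$. In the same way, $z_s-\tau(s)\to z_B-\tau(B)$ on $\widehat B$. On the inserted cylinder, the mean of $z_s-w$ over a horizontal circle does not depend on the circle. Computing this mean near each of the two ends gives
\begin{equation*}
\tau(s)-s\longrightarrow\tau(P)+\tau(B)\pmod{\Z}.
\end{equation*}

A periodic holomorphic function with a limit at $i\infty$ has this limit as its mean over $[0,1]$. This proves the first identity. It also shows that $\int_0^1(z_s-z_P)\,\d s$ vanishes on $\TT^-$. This function is holomorphic on $\TT^-\cup P$, so it vanishes on $P$ as well. The last assertion is Jensen's inequality.
\end{proof}

\subsection{Oscillation of the boundary}
Suppose that $P$ has a top collar $C$ of height $\eta$, and let $a:=\Area_{z_P}(C)$. On the union of the collar and the upper cap,
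\begin{equation*}
z_P(w)=w+\tau(P)+\beta(w),\qquad\beta(w)=\sum_{k\ge1}\beta_ke^{2\pi ikw}.
\end{equation*}
Let $\rho(y):=\int_0^1|\beta'(x+iy)|^2\,\d x$, so that $\int_0^1|z_P'(x+iy)|^2\,\d x=1+\rho(y)$. The function $\rho$ is decreasing. We have $a=\int_{-\eta}^0(1+\rho)$, and $\int_{-\eta}^\infty\rho\le Y(P)$ by Lemma~\ref{lm_capped}\ref{c_a}. Consequently,
\begin{equation}\label{eq_rho}
a\ge\eta,\qquad\rho(y)\le\min\Bigl\{\frac{2a}{\eta},\frac{Y(P)}{y+\eta}\Bigr\}\quad\text{for }y\ge-\eta/2.
\end{equation}

\begin{lemma}\label{lm_osc}
On the top circle of $P$, we have $|\Im z_P-Y(P)|\lesssim\log(2+a/\eta)$, with a universal constant.
\end{lemma}
\begin{proof}
The function $e^{2\pi i(z_P-\tau(P))}$ is a normalized univalent function of $e^{2\pi iw}$ in the unit disk. Koebe's growth theorem gives $|\Im\beta(x+iy)|\lesssim\log(2/y)$ for $y\in(0,1]$. By Cauchy--Schwarz and \eqref{eq_rho},
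\begin{equation*}
|\beta(x)-\beta(x+iy)|\le\sum_k|\beta_k|\min(1,2\pi ky)\lesssim\sqrt{\rho(0)y}\lesssim\sqrt{ay/\eta}.
\end{equation*}
Take $y=1/(2+a/\eta)$.
\end{proof}

\subsection{Local changes of the conformal structure}
The next lemma concerns the uniformization of an annulus without caps.

\begin{lemma}\label{lm_local}
Consider two conformal structures on $A$ which agree outside a set $N$ and differ by distortion at most $\Lambda\ge1$. Let $z$ and $z'$ be the corresponding conformal maps onto straight cylinders of circumference one. Then $\Area_{z'}(N)\le10\Lambda\Area_z(N)$.
\end{lemma}
\begin{proof}
Let $D$ and $D'$ be the two Dirichlet forms. Put $u=\Re z$, $u'=\Re z'$ and $v=u'-u$. The function $v$ is single-valued, so $D(u,v)=D'(u',v)=0$ by \eqref{eq_var}. Hence
\begin{equation*}
D'(v)=D_N(u,v)-D'_N(u,v)\le2\sqrt{\Lambda D_N(u)D'(v)},
\end{equation*}
that is, $D'(v)\le4\Lambda D_N(u)$. Now use $D'_N(u')\le2D'_N(u)+2D'(v)$.
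\end{proof}

\section{Proof of the main result}\label{sec_proof}
Throughout this section we assume \ref{H1}--\ref{H3}, take $n$ large, and write $\ell=\ell^n$, $\CC=\CC(\ell)$ and $m=m(\ell)$. Let $z$ be the conformal map from $\CC$ onto $\R/\Z\times[0,\Mod(\CC)]$. Levels are parametrized by normalized length. For a vertex $v$, let $\st(v)$ be the union of the triangles containing $v$.

\subsection{The modulus}

\subsubsection{Setup of the proof}
We first construct a flat collar below any level $t$ with $0<t<T$. Let $v$ be a vertex of that level. In the layer below, the points within distance $1/4$ of $v$ form a flat sector of angle $\alpha$, where $2\pi/3\le\alpha\lesssim\deg(v)$. Map this sector onto a half-disk by preserving the radius and changing the angle piecewise linearly, with slope one on the first and last $\pi/6$. This map has distortion $\lesssim\deg(v)$.

Consider the points at depth at most $1/8$ in these half-disks, together with the points outside the sectors within distance $1/8$ of the level. The coordinates match along the arcs of radius $1/4$, because $\frac14\sin\frac\pi6=\frac18$. We thus obtain a copy of $\R/\ell_t\Z\times[-1/8,0]$ along level $t$. To \emph{flatten} this set is to give it the flat conformal structure of these coordinates. It is then a collar of height $1/(8\ell_t)$.

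\medskip\noindent
Fix an integer $K$, and a residue class modulo $K$ to be chosen below. The levels $t\in(0,T)$ in this class are called \emph{seams}. Flatten the collar below each seam. Then shear it, so that its top circle moves by an independent uniform fraction of one edge. Let $\CC^*$ be the resulting annulus. The conformal structures of $\CC$ and $\CC^*$ differ only in the stars of the seam vertices $v$, with distortion $\lesssim\deg(v)$.

\medskip\noindent
The seams cut the surface into independent \emph{blocks} $B_1,\dots,B_J$ of at most $K$ layers each. For $j<J$, the block $B_j$ includes its flattened, unsheared top collar $C_j$, of height $\eta_j$. The law of a block is invariant under rotations of its bottom labels. So we may represent $\CC^*$ as
\begin{equation}\label{eq_rep}
\CC^*=B_1\circ_{s_1}B_2\circ_{s_2}\cdots\circ_{s_{J-1}}B_J,
\end{equation}
where the $s_j$ are uniform on $[0,1]$, independent of each other and of the blocks. Since $C_j$ is flat, the twist $s_j$ can be applied at either of its boundary circles.

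\medskip\noindent
Let $m_j$ be the part of the sum $m$ which comes from the layers of $B_j$. For $i<j<J$, let $S_{ij}\subset\CC^*$ be the annulus $C_i\cup B_{i+1}\cup\dots\cup B_j$. It has a collar at both ends.

\subsubsection{Proof of \eqref{eq_main}}
We need three lemmas, which are proved in the following subsections. The first says that the conformal area does not favor vertices of high degree.

\begin{lemma}\label{lm_weight}
Let $A_t$ be the union of the layers adjacent to level $t$. With a universal constant,
\begin{equation*}
\E\sum_{v\in\text{\rm level }t}\deg(v)^2\Area_z(\st(v))\lesssim\E\Area_z(A_t).
\end{equation*}
\end{lemma}

\begin{lemma}\label{lm_block}
Fix $K$. Uniformly in $j$, the following hold.
\begin{enumerate}[(a)]
\item\label{b_a} $\E Y(B_j)=(1+o(1))m_j$.
\item\label{b_b} Let $j\ge2$, and let $P$ be a deterministic annulus with a top collar $C$ of height $\eta_{j-1}$. If $s$ is uniform on $[0,1]$ and independent of $B_j$, then
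\begin{equation*}
\E\bigl[(Y(P\circ_sB_j)-Y(P))^2\bigr]\le C_K\Area_{z_P}(C)\,(1+Y(P)).
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lm_moment}
There is $p=p(K)\in(1,2]$ such that $\|Y(S_{ij})\|_p\le2(1+\E Y(S_{ij}))$ for all $i<j<J$.
\end{lemma}

\begin{proof}[Proof of \eqref{eq_main}]
The proof has four steps.

\medskip\noindent\textbf{Step 1.} We compare $\CC$ with $\CC^*$. Let $\EE$ be the sum of $\deg(v)\Area_z(\st(v))$ over the seam vertices. Using $\Re z$ and $\Im z/\Mod(\CC)$ as test functions in \eqref{eq_var} gives
\begin{equation*}
\Mod(\CC^*)\le\Mod(\CC)+C\EE,\qquad\frac1{\Mod(\CC^*)}\le\frac{\Mod(\CC)+C\EE}{\Mod(\CC)^2}.
\end{equation*}
Hence $|\Mod(\CC^*)-\Mod(\CC)|\le C\EE$. We have $\sum_t\Area_z(A_t)=2\Mod(\CC)$. By Lemma~\ref{lm_weight}, there is therefore a deterministic choice of the residue class for which
\begin{equation}\label{eq_seam}
\E|\Mod(\CC^*)-\Mod(\CC)|\le\frac{C}{K}\,\E\Mod(\CC),
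\end{equation}
with $C$ universal. It now suffices to prove that $\E|\Mod(\CC^*)-m|=o(m)$ for each fixed $K$. Indeed, \eqref{eq_seam} then gives $\E\Mod(\CC)\le2m$ for large $K$ and $n$, and so $\limsup_n\E|\Mod(\CC)-m|/m\le2C/K$.

\medskip\noindent\textbf{Step 2.} Apply Proposition~\ref{pr_twist} to the twists in \eqref{eq_rep} one at a time, starting from the top. Together with Lemmas~\ref{lm_capped}\ref{c_a} and~\ref{lm_block}\ref{b_a}, this gives
\begin{equation}\label{eq_upper}
\E\Mod(\CC^*)\le\E Y(\CC^*)=\sum_j\E Y(B_j)=(1+o(1))m.
\end{equation}
In the same way, $\E Y(S_{ij})=\eta_i+(1+o(1))(m_{i+1}+\dots+m_j)$.

\medskip\noindent\textbf{Step 3.} We find many annuli $S_{ij}$ for which the caps matter little. Let $\bar a_j:=\E\Area_{z_{\CC^*}}(C_j)$. The collars are disjoint, so $\sum_j\bar a_j\le\E Y(\CC^*)$. Fix $\lambda>1$, and call $j<J$ \emph{good} if $\bar a_j\le\lambda m_j$. By \eqref{eq_upper}, the sum of $m_j$ over the other indices is at most $(1/\lambda+o(1))m$.

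Let $i<j$ be good. Average over $s_j$ at the top of $C_j$, and over $s_i$ at the bottom of $C_i$. Proposition~\ref{pr_twist} and its upside-down version give
\begin{equation*}
\E\Area_{z_{S_{ij}}}(C_k)\le\bar a_k\lesssim\lambda K\eta_k\log\max_t\ell_t\qquad\text{for }k\in\{i,j\}.
\end{equation*}
Apply Lemma~\ref{lm_osc} at both ends of $S_{ij}$, followed by Lemma~\ref{lm_teich} and Jensen's inequality. By \ref{H3}, we obtain
\begin{equation}\label{eq_free}
\E\Mod(S_{ij})\ge\E Y(S_{ij})-C\log\bigl(2+C\lambda K\log\max_t\ell_t\bigr)=\E Y(S_{ij})-o(m).
\end{equation}

\medskip\noindent\textbf{Step 4.} Fix $Q\in\N$. Since $\max_jm_j\to0$, we can split $\{1,\dots,J-1\}$ into $Q$ intervals, each with $\sum m_j=(1+o(1))m/Q$. In each interval which has at least two good indices, let $i$ and $j$ be the first and the last of them, and keep $S_{ij}$. The annuli kept are disjoint, and their moduli are independent. Let $Z$ be the sum of their moduli, so that $\Mod(\CC^*)\ge Z$. By Step~3,
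\begin{equation*}
\E Z\ge(1-1/\lambda-o(1))m.
\end{equation*}
By Lemma~\ref{lm_moment}, each term of $Z$ has $L^p$ norm at most $3m/Q$ for large $n$. The von Bahr--Esseen inequality \cite{vBE65} states that $\E|\sum U_k|^p\le2\sum\E|U_k|^p$ for independent centered $U_k$ and $p\in[1,2]$. It gives $\E|Z-\E Z|\lesssim Q^{1/p-1}m$. Therefore
\begin{equation*}
\limsup_n\frac{\E\bigl[(m-\Mod(\CC^*))^+\bigr]}{m}\lesssim\frac1\lambda+Q^{1/p-1}.
\end{equation*}
Let $\lambda,Q\to\infty$. Together with \eqref{eq_upper}, this gives $\E|\Mod(\CC^*)-m|=o(m)$.
\end{proof}

\subsubsection{Proof of Lemma~\ref{lm_weight}}
We compare a vertex of high degree with the configurations obtained by shuffling the nearby triangles.

\begin{proof}[Proof of Lemma~\ref{lm_weight}]
For $v$ on level $t$, let $r^+(v)$ and $r^-(v)$ be the numbers of triangles with apex $v$ in the layers above and below. Since $\deg(v)\le r^+(v)+r^-(v)+4$ and $\sum_v\Area_z(\st(v))\le3\Area_z(A_t)$, it suffices by symmetry to prove the bound with $r^+(v)^2\one\{r^+(v)\ge2^8\}$ in place of $\deg(v)^2$.

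Let the layer above have type $(a,b)$. Read its triangles from left to right, starting at the leftmost upward edge of $v$, and omit the last one, which points up. Given this edge and the other layers, we get a uniform word with $a-1$ letters ``up'' and $b$ letters ``down''. The initial run of down letters has length $r^+(v)$.

For a power of two $k$ with $2^8\le k\le a+b-1$, set $f_k:=3/4+k^{-1/4}$ and $\bar k:=\min(2k,a+b-1)$. Let $E_k(v)$ be the event that the proportion of down letters is at least $f_k$ among the first $k$ letters, and at most $f_{2k}$ among the first $\bar k$.

Suppose that $r^+(v)\ge2^8$, and let $k$ be the largest power of two satisfying the first condition. Then $r^+(v)<2k$. The second condition holds too, either by maximality or because the proportion in the whole word is below $3/4$, by \ref{H2}. So $E_k(v)$ occurs.

Let $\FF$ record everything except the order of the first $\bar k$ letters. Hoeffding's inequality for sampling without replacement \cite{Hoe63} gives
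\begin{equation}\label{eq_hoeff}
\P(E_k(v)\mid\FF)\le e^{-2k(f_k-f_{2k})^2}=e^{-c\sqrt k}.
\end{equation}

Let $N_k(v)$ be the union of the first $\bar k$ triangles, the omitted triangle, and the triangles containing $v$ in the layer below. On $E_k(v)$ there is an up letter among the first $\bar k$, so $\st(v)\subset N_k(v)$.

Suppose that these $\bar k$ letters consist of $a'$ up and $b'$ down letters. In any order, they triangulate the trapezoid with vertices $(0,0)$, $(a',0)$, $(0,1)$ and $(b',1)$, using its integer boundary points. The affine map from an equilateral triangle to any one of these triangles has distortion $\lesssim k^2$. Hence the surfaces for two different orders are related by a homeomorphism of distortion $\lesssim k^4$ which is the identity outside these $\bar k$ triangles.

By Lemma~\ref{lm_local}, given $\FF$, all possible values of $\Area_z(N_k(v))$ agree up to a factor $Ck^4$. With \eqref{eq_hoeff}, this yields
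\begin{equation*}
\E\bigl[\one_{E_k(v)}\Area_z(\st(v))\bigr]\lesssim k^4e^{-c\sqrt k}\,\E\Area_z(N_k(v)).
\end{equation*}
Each triangle belongs to $N_k(v)$ for at most $2k+3$ vertices $v$ of level $t$. Multiply by $(2k)^2$, and sum over $v$ and $k$. The result follows since $\sum_kk^7e^{-c\sqrt k}<\infty$.
\end{proof}

\subsubsection{Proof of Lemma~\ref{lm_block}}\label{sub_block}
In this subsection, constants may depend on $K$ and on the order of a moment. Let $B$ be a block with $k\le K$ layers. Let $L$ be the length of its bottom level, and put $\eta:=1/(8L)$. By \ref{H2}, all its levels have length $(1+o(1))L$.

We absorb an independent uniform twist $s$ into the bottom parametrization, so that the vertex with label $i$ has coordinate $i/L+s$. This does not change $Y(B)$.

\paragraph{Two horizontal coordinates.}
We work on the universal cover of $B$. From a vertex $v$, move repeatedly to the leftmost neighbor on the level below, and let $\xi^-(v)$ be the coordinate of the bottom vertex reached. Define $\xi^+(v)$ in the same way by moving up to the top. Extend $\xi^\pm$ affinely to the triangles. These functions have period one and are nondecreasing along each level. Define the periodic functions
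\begin{equation*}
V^+(x):=\xi^+(x)-x\quad\text{on the bottom circle},\qquad V^-(x):=\xi^-(x)-x\quad\text{on the top circle}.
\end{equation*}
Lemma~\ref{lm_app} shows that, for $V=V^\pm$ and for points $x,x'$ at distance $d$,
\begin{equation}\label{eq_V}
\|V(x)-V(x')\|_q\lesssim\min\bigl\{d,\sqrt{d/L}\bigr\},\qquad\E\NN_V(0)=(1+o(1))\frac{2k\log L}{\pi L}.
\end{equation}
It also shows that, for every $x$ and every fixed $C$,
\begin{equation}\label{eq_xi}
\E D_B(\xi^\pm)\lesssim L^{-1},\qquad\bigl\|D_{\{|\xi^--x|\le C/L\}}(\xi^-)\bigr\|_2\lesssim L^{-2}.
\end{equation}

\noindent
Let $U^\pm$ be the bounded harmonic extension of $V^\pm$ to $\TT^+$. The gradient of the half-plane Poisson kernel is $O((x^2+y^2)^{-1})$. So \eqref{eq_V} and Minkowski's inequality give
\begin{equation}\label{eq_grad}
\|\nabla U^\pm(x+iy)\|_q\lesssim\begin{cases}\log(2/(Ly)),&0<y\le1/L,\\(Ly)^{-1/2},&1/L\le y\le1,\\L^{-1/2}e^{-2\pi y},&y\ge1.\end{cases}
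\end{equation}
In the same way, $\|U^\pm(x+iy)-V^\pm(x)\|_q\lesssim\sqrt{y/L}$.

\paragraph{Collapsing the block.}
Define a continuous map $F$ from the union of $B$ and its upper cap to $\TT^+$ by
\begin{equation*}
F:=\xi^-\quad\text{on }B,\qquad F(w):=w+U^-(w)\quad\text{on the cap}.
\end{equation*}
It is the identity on the bottom circle. Since $\xi^-$ is nondecreasing, $1+\partial_xU^->0$, and so $F$ maps the open cap diffeomorphically onto the interior of $\TT^+$.

The failure of $F$ to be conformal is measured by the density
\begin{equation*}
g:=|\bar\partial F|\bigl(|\partial F|+|\bar\partial F|\bigr),
\end{equation*}
whose integral does not depend on the choice of conformal coordinate. On $B$ we have $g=\frac12|\nabla\xi^-|^2$. On the cap we have $g\lesssim|\nabla U^-|+|\nabla U^-|^2$.

\begin{lemma}\label{lm_transport}
There is a random function $W\ge0$ on $\{\Im w>-\eta/2\}$, determined by $B$ and $s$, such that
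\begin{equation*}
\|W(x+iy)\|_2\lesssim(L(y+\eta))^{-1/2}e^{-y},\qquad\int|f\circ F|^2\,g\le\int|f|^2\,W
\end{equation*}
for every function $f$ which is holomorphic on $\{w\in\TT:\Im w>-\eta\}$.
\end{lemma}
\begin{proof}
For a point $p$ in the domain of $F$, let $r(p):=\frac12\min\{\Im F(p)+\eta,1\}$, and set
\begin{equation*}
W(w):=\int\frac{\one\{|F(p)-w|<r(p)\}}{\pi r(p)^2}\,g(p)\,\d p.
\end{equation*}
The second inequality is the submean property of $|f|^2$. For the first, let $\varrho:=\Im w+\eta$. If $\varrho\ge1$, it follows from \eqref{eq_grad} and Minkowski's inequality.

Let $\varrho<1$. Only points with $\Im F(p)+\eta$ comparable to $\varrho$ contribute to $W(w)$. Points of $B$ contribute only when $\varrho\lesssim1/L$, and their contribution has $L^2$ norm $\lesssim1$ by \eqref{eq_xi}.

The contributing points of the cap lie in a strip $S$ on which $\Im p+\eta$ is comparable to $\varrho$. Changing $s$ translates $F$ and leaves $g$ unchanged. Averaging over $s$ first, we see that the second moment of their contribution is at most a constant times
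\begin{equation}\label{eq_W}
\varrho^{-4}\cdot\varrho\iint_{S\times S}\|g(p)\|_4\,\|g(p')\|_4\;\P\bigl(|\Re F(p)-\Re F(p')|\le C\varrho\bigr)^{1/2}\,\d p\,\d p'.
\end{equation}
Let $d$ be the horizontal distance between $p$ and $p'$. If $d\ge2C\varrho$, the event in \eqref{eq_W} forces $|U^-(p)-U^-(p')|\ge d/2$. This difference has $L^8$ norm $\lesssim\sqrt{d/L}$, and $L\varrho\gtrsim1$. Hence the probability is $\lesssim(1+d/\varrho)^{-4}$ for all $d$.

By \eqref{eq_grad}, the integral over the heights of $S$ of $\sup_x\|g(x+iy)\|_4$ is $\lesssim\varrho(L\varrho)^{-1/2}$. The two horizontal integrations give a factor $\lesssim\varrho$. So \eqref{eq_W} is $\lesssim\varrho^{-3}\cdot\varrho^2(L\varrho)^{-1}\cdot\varrho=(L\varrho)^{-1}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm_block}]
We prove the two bounds in \ref{b_a}, and then \ref{b_b}.

\medskip\noindent\textbf{Step 1.} Let $u:=(\xi^-+\xi^+)/2$ on $B$. On the bottom and top circles, $u-x$ equals $V^+/2$ and $V^-/2$ respectively. Extend $u-\Re w$ harmonically to the caps. By Lemma~\ref{lm_capped}\ref{c_a}, \eqref{eq_V} and \eqref{eq_xi},
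\begin{equation*}
\E Y(B)\le\tfrac14\E\NN_{V^+}(0)+\tfrac14\E\NN_{V^-}(0)+O(1/L)=(1+o(1))\frac{k\log L}{\pi L}.
\end{equation*}

\medskip\noindent\textbf{Step 2.} For the lower bound, write $\NN:=\NN_{V^+}$. Let $f$ be holomorphic in the interior of $\TT^+$ with $\Re f=U^+$, and put $\phi(w):=-\frac12\Im f(w+i\eta)$. Expanding in Fourier series gives
\begin{equation*}
D_{\TT^+}(\phi)=\tfrac14\NN(\eta),\qquad\int_0^1\phi(x)\,\d V^+(x)=\tfrac12\NN(\eta/2)\ge\tfrac12\NN(\eta).
\end{equation*}
Define $h:=\phi\circ F$ on $B$ and its upper cap, and $h(w):=\phi(\bar w)$ on the lower cap. Let $\Gamma:=\int|f'(F+i\eta)|^2\,g$. By Lemma~\ref{lm_transport}, \eqref{eq_grad} and Cauchy--Schwarz,
\begin{equation*}
\E\Gamma\le\int\|f'(w+i\eta)\|_4^2\,\|W(w)\|_2\lesssim\int_{-\eta/2}^\infty(L(y+\eta))^{-3/2}\,\d y\lesssim L^{-1}.
\end{equation*}
The squared operator norm of the differential of $F$ equals its Jacobian plus $2g$, and the Jacobian vanishes on $B$. Therefore
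\begin{equation*}
D_B(h)\le\Gamma,\qquad D(h)\le2D_{\TT^+}(\phi)+\Gamma=\tfrac12\NN(\eta)+\Gamma.
\end{equation*}
Next, Stokes' formula on $B$ gives
\begin{equation*}
\Pi(h)=\int_0^1\phi\,\d V^++\int_B\d\xi^+\wedge\d h\ge\tfrac12\NN(\eta)-\sqrt{\Gamma\,D_B(\xi^+)}.
\end{equation*}
By \eqref{eq_grad}, we have $\E\NN(\eta)=\E\NN(0)-O(1/L)$. Lemma~\ref{lm_capped}\ref{c_b} now yields
\begin{equation*}
\E Y(B)\ge\tfrac12\E\NN(0)-O(1/L)=(1+o(1))\frac{k\log L}{\pi L}.
\end{equation*}
This proves \ref{b_a}.

\medskip\noindent\textbf{Step 3.} Let $P$ be as in \ref{b_b}, and let $a:=\Area_{z_P}(C)$. On the capped surface of $P\circ_sB$, let $\zeta$ be the uniformizing map. Define also $\tilde\zeta:=z_P$ on $\TT^-\cup P$, and $\tilde\zeta:=z_P\circ F$ on $B$ and its upper cap.

The difference $e:=\zeta-\tilde\zeta$ is single-valued and has finite energy. It vanishes at the lower end. As $F(w)-w$ is real on the cap, the limit $e(+i\infty)$ has imaginary part $Y(P\circ_sB)-Y(P)$. Since $\d\zeta\wedge\d\zeta=0$,
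\begin{equation*}
e(+i\infty)=\int\d\zeta\wedge\d e=-\int\d\zeta\wedge\d\tilde\zeta.
\end{equation*}
Moreover, $\int|\partial e|^2=\int|\bar\partial e|^2=\int|\bar\partial\tilde\zeta|^2$, because $e$ is single-valued. Writing $\partial\zeta=\partial\tilde\zeta+\partial e$, we obtain
\begin{equation*}
|Y(P\circ_sB)-Y(P)|\le2\int|\partial\zeta|\,|\bar\partial\tilde\zeta|\le2\int|\partial\tilde\zeta|\,|\bar\partial\tilde\zeta|+2\int|\bar\partial\tilde\zeta|^2=2\int|z_P'\circ F|^2\,g.
\end{equation*}
The function $z_P'$ is deterministic and holomorphic on $\{\Im w>-\eta\}$. By Lemma~\ref{lm_transport}, Minkowski's inequality and \eqref{eq_rho},
\begin{equation*}
\|Y(P\circ_sB)-Y(P)\|_2\lesssim\int_0^\infty\Bigl(e^{-\varrho}+\min\Bigl\{La,\frac{Y(P)}{\varrho}\Bigr\}\Bigr)\frac{\d\varrho}{\sqrt{L\varrho}}\lesssim L^{-1/2}+\sqrt{a\,Y(P)}.
\end{equation*}
Since $a\ge\eta=1/(8L)$, this proves \ref{b_b}.
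\end{proof}

\subsubsection{Proof of Lemma~\ref{lm_moment}}
The constant in Lemma~\ref{lm_block}\ref{b_b} is not small. As in Meyers' estimate for elliptic equations, this is harmless when $p$ is close to one.

\begin{proof}[Proof of Lemma~\ref{lm_moment}]
Let $P_i:=C_i$, and $P_k:=P_{k-1}\circ_{s_{k-1}}B_k$ for $i<k\le j$, so that $P_j=S_{ij}$. Let $\FF_k$ be generated by the blocks and twists in $P_k$. By Proposition~\ref{pr_twist},
\begin{equation*}
M_k:=1+Y(P_k)+\sum_{k<l\le j}\E Y(B_l),\qquad i\le k\le j,
\end{equation*}
is a martingale, with $M_i=1+\E Y(S_{ij})$. It is bounded, because the blocks take finitely many values and $Y$ is continuous in the twists.

Let $a_k:=\Area_{z_{P_k}}(C_k)$ and $\tilde a_k:=\Area_{z_{P_j}}(C_k)$. Lemma~\ref{lm_block}\ref{b_b}, Proposition~\ref{pr_twist} and Lemma~\ref{lm_capped}\ref{c_a} give, respectively,
\begin{equation*}
\E[(M_{k+1}-M_k)^2\mid\FF_k]\le C_Ka_kM_k,\qquad a_k\le\E[\tilde a_k\mid\FF_k],\qquad\sum_k\tilde a_k\le M_j.
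\end{equation*}
For $p\in(1,2]$ and $x\ge-1$, concavity of $(1+x)^{p-1}$ gives $(1+x)^p\le1+px+(p-1)x^2$. Apply this with $x=(M_{k+1}-M_k)/M_k$ and sum over $k$. We get
\begin{equation*}
\E M_j^p-M_i^p\le(p-1)C_K\sum_k\E[M_k^{p-1}\tilde a_k]\le(p-1)C_K\,\E\bigl[(\max_kM_k)^{p-1}M_j\bigr].
\end{equation*}
By the inequalities of H\"older and Doob, the last expectation is at most
\begin{equation*}
\Bigl(\frac p{p-1}\Bigr)^{p-1}\E M_j^p\le3\,\E M_j^p.
\end{equation*}
If $3(p-1)C_K\le1/2$, it follows that $\E M_j^p\le2M_i^p$.
\end{proof}

\subsection{The resistance}
\begin{proof}[End of the proof of Theorem~\ref{th_main}]
Extend the voltage function affinely to the equilateral triangles. The Dirichlet integral over a triangle is $1/(2\sqrt3)$ times the sum of the squared increments along its sides. So \eqref{eq_var} gives $\Res(\CC)\le\Mod(\CC)/\sqrt3$, and the upper bound follows from \eqref{eq_main}.

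For the lower bound, define $u(v):=0$ on level $0$ and $u(v):=\Mod(\CC)$ on level $T$. For any other vertex $v$, let $u(v)$ be the mean of $\Im z$ over some triangle containing $v$. Apply the Poincar\'e inequality to pairs of adjacent triangles along a chain in $\st(v)\cup\st(v')$, and the trace inequality at the boundary. For every edge $vv'$, this gives
\begin{equation*}
(u(v)-u(v'))^2\lesssim\deg(v)\Area_z(\st(v))+\deg(v')\Area_z(\st(v')).
\end{equation*}
Dirichlet's principle then yields
\begin{equation*}
\Res(\CC)\gtrsim\frac{\Mod(\CC)^2}{\sum_v\deg(v)^2\Area_z(\st(v))}.
\end{equation*}
By Lemma~\ref{lm_weight} and \eqref{eq_main}, the denominator has mean $\lesssim m$. Hence there is a universal $c>0$ such that $\P(\Res(\CC)\ge4cm)\ge3/4$ for large $n$.

Now fix $Q$, and cut the profile into $Q$ consecutive profiles, each carrying a fraction $(1+o(1))/Q$ of $m$. Each satisfies \ref{H1}--\ref{H3}. Their resistances are independent, and their sum is at most $\Res(\CC)$. By Chebyshev's inequality, $\limsup_n\P(\Res(\CC)<cm)\lesssim1/Q$. Let $Q\to\infty$.
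\end{proof}

\section{Application to the uniform infinite causal triangulation}\label{sec_uict}

\subsection{The profile satisfies the assumptions}
\begin{lemma}\label{lm_profile}
Almost surely, $L_t\to\infty$ and $L_{t+1}/L_t\to1$. In probability,
\begin{equation*}
\frac1{(\log n)^2}\sum_{t<n}\frac{\log L_t}{L_t}\longrightarrow\frac12.
\end{equation*}
\end{lemma}
\begin{proof}
Iterating the generating function of the geometric law gives $\P(L_t=k)=kt^{k-1}/(t+1)^{k+1}$. Given $L_t$, the increment $L_{t+1}-L_t$ has mean $2$, variance $2L_t+2$, and $q$-th absolute moment $O(L_t^{q/2})$. Thus $\P(|L_{t+1}-L_t|>L_t^{2/3}\mid L_t)\lesssim L_t^{-2}$. Since $\sum_t\E L_t^{-2}<\infty$, the first two claims follow from the Borel--Cantelli lemma.

Let $\psi(x):=\frac12(\log x)^2$. By Taylor's formula, $\psi(L_{t+1})-\psi(L_t)$ has conditional mean
\begin{equation*}
\frac{\log L_t+1}{L_t}+O\Bigl(\frac{1+\log L_t}{L_t^{3/2}}\Bigr)
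\end{equation*}
and conditional variance $O((1+\log L_t)^2/L_t)$. The explicit law of $L_t$ shows that the error terms have summable means, that $\E\sum_{t<n}1/L_t=O(\log n)$, and that the martingale part of $\psi(L_n)$ has variance $O((\log n)^3)$. Since $\psi(L_n)/(\log n)^2\to1/2$ in probability, the last claim follows.
\end{proof}

\noindent
Write $\Mod[s,t]$ and $\Res[s,t]$ for the modulus and resistance of the part of the UICT between levels $s$ and $t$. Let $k_n\to\infty$ with $k_n=o(\log n)$, and fix $0<s<t$. By Lemma~\ref{lm_profile} and the convergence $X^n\to X$, assumptions \ref{H1}--\ref{H3} hold in probability for the profile between levels $k_n$ and $n$. They also hold in probability between levels $\lfloor ns\rfloor$ and $\lfloor nt\rfloor$.

Pass to a.s.\ convergent subsequences, and apply Theorem~\ref{th_main} conditionally on the profile. We find that, in probability,
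\begin{equation}\label{eq_uict}
\frac{\Mod[k_n,n]}{(\log n)^2}\to\frac1{2\pi},\qquad\frac{\pi\Mod[\lfloor ns\rfloor,\lfloor nt\rfloor]}{\log n}-\int_s^t\frac{\d u}{X^n_u}\to0.
\end{equation}
In particular, $\Mod[1,n]$ increases to infinity a.s. This shows that the punctured surface is conformally equivalent to $\C/\Z$.

\subsection{Convergence of the embedding}
\begin{proof}[Proof of Theorem~\ref{th_uict}]
Let $y_t^-$ and $y_t^+$ be the minimum and maximum of $\Im z$ on the closed curve formed by level $t$. Both are nondecreasing in $t$. By Lemma~\ref{lm_teich},
\begin{equation}\label{eq_gap}
|y_t^--y_s^+-\Mod[s,t]|\le C_0\qquad\text{whenever }\Mod[s,t]>C_0.
\end{equation}
For $s<t<u$, we have
\begin{equation*}
y_t^+-y_t^-=(y_u^--y_s^+)-(y_t^--y_s^+)-(y_u^--y_t^+).
\end{equation*}
The integrals in \eqref{eq_uict} are additive. So \eqref{eq_uict} and \eqref{eq_gap} imply that, for each fixed $t>0$,
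\begin{equation}\label{eq_osc}
y^+_{\lfloor nt\rfloor}-y^-_{\lfloor nt\rfloor}=o(\log n)\qquad\text{in probability}.
\end{equation}

Choose $k_n\to\infty$ so slowly that $k_n=o(\log n)$ and $y^+_{k_n}=o(\log n)$ in probability. Then \ref{u_a} follows from \eqref{eq_uict}, \eqref{eq_gap} and \eqref{eq_osc}.

The same three estimates show that $h_n(v)-\int_1^t\d u/X^n_u\to0$ in probability, uniformly over the vertices $v$ of level $\lfloor nt\rfloor$, for each fixed $t>0$. By monotonicity of $y^\pm$, this is uniform for $t$ in compact subsets of $(0,\infty)$. Level $\lfloor nt\rfloor$ has $nX^n_t$ vertices. Also, $\Theta$ a.s.\ maps $(0,\infty)$ onto $\R$. By monotonicity again, the vertices with $h_n$ in a given compact set lie on levels in $[\varepsilon n,n/\varepsilon]$, with probability close to one when $\varepsilon$ is small. This proves \ref{u_b}.

Finally, let $R_n$ be the resistance from the root to level $n$. Wiring level $k_n$ shows that $R_n\ge\Res[k_n,n]$. Conversely, take the unit current flow from level $k_n$ to level $n$, and feed its sources from the root along paths of length $k_n$. By convexity, the added flow has energy at most $k_n$. Thomson's principle gives
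\begin{equation*}
\sqrt{R_n}\le\sqrt{\Res[k_n,n]}+\sqrt{k_n}.
\end{equation*}
Now \ref{u_c} follows from Theorem~\ref{th_main} and Lemma~\ref{lm_profile}.
\end{proof}

\appendix
\section{Some standard estimates for random layers}\label{sec_app}
\begin{lemma}\label{lm_app}
In the setting of Subsection~\ref{sub_block}, the estimates \eqref{eq_V} and \eqref{eq_xi} hold.
\end{lemma}
\begin{proof}
Reflecting a uniform layer in a horizontal line gives a uniform layer. Apart from the last bound in \eqref{eq_xi}, it therefore suffices to treat one of the two directions.

\medskip\noindent\textbf{Step 1.} In a layer of type $(a,b)$, let $\varphi(i)$ be the leftmost top neighbor of the bottom vertex $i$. The increments of $\varphi$ form a uniform composition of $b$ into $a$ nonnegative parts. Equivalently, they are independent geometric variables of mean $b/a$, conditioned on their sum. By the local limit theorem, the law of any $j\le a/2$ of them has bounded density with respect to the unconditioned law. Passing to the complement when $j>a/2$, we get
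\begin{equation*}
\|\varphi(i+j)-\varphi(i)-jb/a\|_q\lesssim\sqrt j.
\end{equation*}
In particular, degrees have bounded moments. Iterating over the $k$ independent layers and interpolating linearly gives the first bound in \eqref{eq_V}.

The law of $\varphi(i+j)-\varphi(i)$ is beta-binomial. If $d=j/a$ and $d'=(\varphi(i+j)-\varphi(i))/b$, then
\begin{equation*}
\E d'=d,\qquad\E[d'(1-d')]=d(1-d)\Bigl(1-\frac{a+b}{b(a+1)}\Bigr).
\end{equation*}
Iterating, we find that for two bottom vertices at distance $d$,
\begin{equation*}
\E(V^+(x)-V^+(x'))^2=\kappa\,d(1-d),\qquad\kappa=(1+o(1))\,2k/L.
\end{equation*}
For general points at distance $d\ge1/L$, the same formula holds up to an error $O(\sqrt d\,L^{-3/2})$. This error and the range $d<1/L$ contribute $O(1/L)$ to \eqref{eq_douglas}. Hence $\E\NN_{V^+}(0)=\pi^{-1}\kappa\log L+O(1/L)$, which is the second part of \eqref{eq_V}.

\medskip\noindent\textbf{Step 2.} We check that the number of paths of a fixed length from a given labelled vertex has bounded moments. By invariance under rotations of the labels, we may average over the vertices of $B$ as well as over $B$. Let $\|\cdot\|_q$ refer to this joint average. For $f\ge0$, let $\mathsf Af(v)$ be the sum of $f(v')$ over the edges $vv'$. Jensen's inequality, followed by Cauchy--Schwarz over edges and then over vertices, gives
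\begin{equation*}
\|\mathsf Af\|_q^q\le\|\deg^{2q+1}\|_1^{1/2}\,\|\deg\cdot f^{2q}\|_1^{1/2}\lesssim\|f\|_{4q}^q.
\end{equation*}
Iterating from $f=1$ proves the claim.

\medskip\noindent\textbf{Step 3.} Let $vv'$ be an edge, and consider the two descending paths which define $\xi^-(v)$ and $\xi^-(v')$. By planarity, an upward path from any bottom vertex between their endpoints meets one of them. Such a bottom vertex is therefore within distance $2K+1$ of $v$.

It follows that $L$ times the oscillation of $\xi^-$ on a triangle is bounded by the number of paths of length at most $2K+1$ from its vertices. It also follows that every triangle meeting $\{|\xi^--x|\le C/L\}$ is within bounded distance of the bottom vertex nearest to $x$. The energy of $\xi^-$ on a triangle is at most a constant times its squared oscillation, times the largest degree of its vertices. The degree factor accounts for the flattened collar. Since $B$ has $O(L)$ triangles, Step~2 and H\"older's inequality give \eqref{eq_xi}.
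\end{proof}

\begin{thebibliography}{AGSW13}
\small
\bibitem[AB60]{AB60} L.~Ahlfors and L.~Bers. Riemann's mapping theorem for variable metrics. \emph{Ann. of Math.} \textbf{72} (1960).
\bibitem[AB02]{AB02} A.~Avila and J.~Bochi. A formula with some applications to the theory of Lyapunov exponents. \emph{Israel J. Math.} \textbf{131} (2002).
\bibitem[AGSW13]{AGSW13} J.~Ambj{\o}rn, L.~Glaser, Y.~Sato and Y.~Watabiki. 2d CDT is 2d Ho\v{r}ava--Lifshitz quantum gravity. \emph{Phys. Lett. B} \textbf{722} (2013).
\bibitem[AL98]{AL98} J.~Ambj{\o}rn and R.~Loll. Non-perturbative Lorentzian quantum gravity, causality and topology change. \emph{Nuclear Phys. B} \textbf{536} (1998).
\bibitem[BG15]{BG15} X.~Buff and N.~Goncharuk. Complex rotation numbers. \emph{J. Mod. Dyn.} \textbf{9} (2015). arXiv:1308.3510.
\bibitem[BGS25]{BGS25} F.~Bertacco, E.~Gwynne and S.~Sheffield. Scaling limits of planar maps under the Smith embedding. \emph{Ann. Probab.} \textbf{53} (2025), 1138--1196. arXiv:2306.02988.
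\bibitem[BSST40]{BSST40} R.~L.~Brooks, C.~A.~B.~Smith, A.~H.~Stone and W.~T.~Tutte. The dissection of rectangles into squares. \emph{Duke Math. J.} \textbf{7} (1940), 312--340.
\bibitem[CHN20]{CHN20} N.~Curien, T.~Hutchcroft and A.~Nachmias. Geometric and spectral properties of causal maps. \emph{J. Eur. Math. Soc.} \textbf{22} (2020).
\bibitem[DJW10]{DJW10} B.~Durhuus, T.~Jonsson and J.~F.~Wheater. On the spectral dimension of causal triangulations. \emph{J. Stat. Phys.} \textbf{139} (2010).
\bibitem[GMS21]{GMS21} E.~Gwynne, J.~Miller and S.~Sheffield. The Tutte embedding of the mated-CRT map converges to Liouville quantum gravity. \emph{Ann. Probab.} \textbf{49} (2021), 1677--1717.
\bibitem[Her83]{Her83} M.~R.~Herman. Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2. \emph{Comment. Math. Helv.} \textbf{58} (1983).
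\bibitem[Hoe63]{Hoe63} W.~Hoeffding. Probability inequalities for sums of bounded random variables. \emph{J. Amer. Statist. Assoc.} \textbf{58} (1963).
\bibitem[Hol26]{Hol26} N.~Holden. The Tutte embedding of tree-weighted planar maps converges to Liouville quantum gravity (2026). arXiv:2610.10501.
\bibitem[HS23]{HS23} N.~Holden and X.~Sun. Convergence of uniform triangulations under the Cardy embedding. \emph{Acta Math.} \textbf{230} (2023). arXiv:1905.13207.
\bibitem[HY26]{HY26} N.~Holden and P.~Yu. The circle packing and Riemann uniformization embedding of tree-weighted planar maps converge to Liouville quantum gravity (2026). arXiv:2610.10505.
\bibitem[McM94]{McM94} C.~T.~McMullen. \emph{Complex dynamics and renormalization}. Princeton University Press, 1994.
\bibitem[SYZ13]{SYZ13} V.~Sisko, A.~Yambartsev and S.~Zohren. Growth of uniform infinite causal triangulations. \emph{J. Stat. Phys.} \textbf{150} (2013).
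\bibitem[vBE65]{vBE65} B.~von Bahr and C.-G.~Esseen. Inequalities for the $r$th absolute moment of a sum of random variables, $1\le r\le2$. \emph{Ann. Math. Statist.} \textbf{36} (1965).
\end{thebibliography}

\end{document}
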